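\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\newtheorem*{corC}{Corollary~C}
\newtheorem*{corD}{Corollary~D}
\newtheorem*{thmE}{Theorem~E}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\rd}{\widehat d}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Automorphisms of hyperbolic groups have rational growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ be an automorphism of a virtually torsion-free hyperbolic group. We show that, for every element $g$ and every finite generating set, the word lengths of the iterates $\varphi^n(g)$ satisfy a linear recurrence. For these groups, this turns the growth estimates of Coulon, Hilion, Horbez and Levitt into exact formulas. The underlying result is that geodesic words for the elements $\varphi^n(g)$ are generated by iterating a single substitution.
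\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

Let $G$ be a group with a finite generating set $S$ and let $\varphi$ be an automorphism. The most basic invariant of the orbit of an element $g$ is the sequence of word lengths $|\varphi^n(g)|_S$. In arbitrary finitely generated groups, automorphisms can grow in exotic ways \cite{Coulon}.

Negative curvature imposes strong restrictions. For surface groups, these follow from Thurston's classification of mapping classes \cite{Thurston}. For free groups, train track maps show that every orbit grows like $n^d\lambda^n$ \cite{BH,Levitt09}. Coulon, Hilion, Horbez and Levitt recently obtained the same conclusion for all torsion-free hyperbolic groups and, more generally, for toral relatively hyperbolic groups \cite{CHHL}.

All these are estimates up to multiplicative constants, and they leave open what the sequence itself can be. Two classical theorems suggest an answer. Cannon showed that the growth series of a hyperbolic group is rational for every generating set \cite{Cannon}. Diller and Favre showed that the degrees of the iterates of a birational map of the plane satisfy a linear recurrence \cite{DF}. We prove the corresponding statement for automorphisms of hyperbolic groups. Write $\ell_S(g):=\lim_m|g^m|_S/m$ for the stable length.

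\begin{thmA}
Let $G$ be a virtually torsion-free hyperbolic group with a finite generating set $S$. For all $\varphi\in\Aut(G)$ and $g\in G$, the series
\[\sum_{n\geq0}|\varphi^n(g)|_S\,z^n\qquad\text{and}\qquad\sum_{n\geq0}\ell_S(\varphi^n(g))\,z^n\]
are rational functions.
\end{thmA}

Theorem~A does not extend to the toral relatively hyperbolic groups of \cite{CHHL}; it already fails for $\Z^3$. Let $\varphi$ have characteristic polynomial $x^3+x-1$. Its dominant eigenvalues are $re^{\pm i\theta}$, with $\theta/\pi$ irrational. For $g\neq0$ and the standard generators, we have $|\varphi^n(g)|/r^n=F(n\theta)+o(1)$, where $F$ is a nonzero sum of functions $a|\cos(t+b)|$ with $a\geq0$. Since $F$ has corners, infinitely many of its Fourier coefficients are nonzero. Each would contribute a characteristic root to a linear recurrence.

Theorem~A is a consequence of a description of the elements $\varphi^n(g)$ themselves. We denote by $A^*$ the free monoid on a set $A$.

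\begin{thmB}
In the setting of Theorem~A, there exist a finite set $A$, a letter $a\in A$ and monoid homomorphisms $\sigma\colon A^*\to A^*$ and $\tau\colon A^*\to(S^{\pm1})^*$ such that, for every $n\geq0$, the word $\tau\sigma^n(a)$ is a geodesic representative of $\varphi^n(g)$.
\end{thmB}

If the word ``geodesic'' is dropped, this is trivial: take $\sigma$ to be any lift of $\varphi$. The point is that a substitution can account for all cancellation, in the same way as a train track map does for a free group.

Theorem~B yields a true asymptotic equivalent for the growth, and an analogue of the Skolem--Mahler--Lech Theorem.

\begin{corC}
In the setting of Theorem~A, suppose that $g\neq1$. There exist an integer $d\geq0$, an algebraic number $\lambda\geq1$ and a periodic sequence of positive algebraic numbers $c_n$ such that $|\varphi^n(g)|_S/(c_nn^d\lambda^n)\to1$.
\end{corC}

\begin{corD}
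In the setting of Theorem~A, let $H\leq G$ be quasiconvex. The set $\{n\geq0\mid\varphi^n(g)\in H\}$ is the union of a finite set and finitely many arithmetic progressions.
\end{corD}

When $G$ is free and $S$ is a basis, these results can be extracted from the completely split train track maps of Feighn and Handel \cite{FH}, and we claim no novelty in that case; compare \cite{HL}. We have not found the general question treated, or formally posed, in the literature. Our proof does not cover hyperbolic groups that are not virtually torsion-free.

Orbits alone do not suffice for an induction, and we follow \cite{CHHL} in considering a larger class of sequences, built from what are there called \emph{palangres}. We use this name for the sequences $\alpha^n\beta^{-n}$, where $\alpha$ and $\beta$ are elements of the coset $Gt$ in the mapping torus $G\rtimes_{\varphi}\langle t\rangle$. A sequence in $G$ is \emph{morphic} if a substitution generates uniformly quasigeodesic words representing it; see Definition~\ref{morphic}.

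\begin{thmE}
In a virtually torsion-free hyperbolic group, every palangre is morphic.
\end{thmE}

When $\varphi$ grows polynomially, the mapping torus virtually acts on a tree, and we read the substitution off a geodesic in this tree. In general, Dahmani and Krishna showed that the mapping torus is hyperbolic relative to its polynomially growing part \cite{DK}. We deduce that long subsegments of the geodesics $[1,\alpha^n\beta^{-n}]$ always expand, and that deep excursions into polynomially growing subgroups stay far from each other. This allows us to cut these geodesics into pieces that evolve independently. Apart from finitely many kinds of piece, we only encounter palangres of polynomially growing subgroups.

{\bf Structure of the paper.} Section~\ref{prelims} collects the facts that we need on substitutions and shows how to pass from quasigeodesics to geodesics. Section~\ref{polynomial} deals with polynomially growing automorphisms. We prove Theorem~E in Section~\ref{ladders} and deduce the other results in Section~\ref{lengths}.

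\section{Preliminaries.}\label{prelims}

\subsection{Substitutions.}

A \emph{system} is a finite family of sequences of words $(W_a(n))_{n\geq0}$, $a\in A$, over a finite alphabet, such that every $a\in A$ has a recursion
\[W_a(n+1)=W_{a_1}(n)\cdots W_{a_r}(n),\]
where $a_1,\dots,a_r\in A$ do not depend on $n$. We allow $r=0$. Setting $\sigma(a):=a_1\cdots a_r$ and $\tau(a):=W_a(0)$, we have $W_a(n)=\tau\sigma^n(a)$. A sequence of words is \emph{HD0L} if it belongs to a system; see \cite{RS} for the general theory.

By a \emph{transducer} we mean a deterministic finite automaton that writes a word at each transition. The following properties are classical.

\begin{lem}\label{closure}
\begin{enumerate}
\item HD0L sequences are closed under termwise concatenation, reversal, monoid homomorphisms, and adding or deleting finitely many initial terms.
\item If $W(n)$ is HD0L, so is $W(1)W(2)\cdots W(n)$.
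\item If $(W(qn+j))_n$ is HD0L for each $0\leq j<q$, so is $W(n)$.
\item If a transducer reads an HD0L sequence, its outputs form an HD0L sequence and its final states are eventually periodic.
\end{enumerate}
\end{lem}
\begin{proof}
A termwise product of members of a system can be adjoined to the system. So can a sequence with $U(n+1)=W_a(n)$ and $U(0)$ arbitrary, or one with $U(n+1)=U(n)W_a(n+1)$. Parts~$(1)$ and~$(2)$ follow.

Given a system $(W_a)$, let $W_{a,j}(m)$ be $W_a(n)$ if $m=qn+j$, and the empty word if $m\not\equiv j\pmod q$. We have $W_{a,j}(m+1)=W_{a,j-1}(m)$ for $1\leq j<q$, while $W_{a,0}(m+1)=W_{a_1,q-1}(m)\cdots W_{a_r,q-1}(m)$. Thus these sequences form a system, and part~$(3)$ follows from part~$(1)$.

For part~$(4)$, consider the maps that the words $W_a(n)$, $a\in A$, induce on the set of states. Their values at $n+1$ are determined by those at $n$, so they are eventually periodic, say with period $p$. Let $T_{a,s}(n)$ be the output on $W_a(n)$ starting from the state $s$. For large $n$, the word $T_{a,s}(n+p)$ is a product of words $T_{b,s'}(n)$, and the list of factors depends only on $a$, $s$ and $n\bmod p$. We conclude by parts~$(1)$ and~$(3)$.
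\end{proof}

\subsection{Morphic sequences.}

Let $G$ be a hyperbolic group with a finite symmetric generating set $S$. We write $d$ for the word metric and $|\cdot|$ for word length. A word is \emph{$K$-quasigeodesic} if each subword representing an element $x$ has at most $K|x|+K$ letters.

\begin{defn}\label{morphic}
A sequence in $G$ is \emph{morphic} if, for some $K$, it is represented by an HD0L sequence of $K$-quasigeodesic words.
\end{defn}

By Lemma~\ref{closure}, morphic sequences are preserved by homomorphisms that are quasi-isometric embeddings. In particular, the notion does not depend on $S$. They are also preserved by multiplication by a constant on either side and by changing finitely many terms, and they can be interlaced as in part~$(3)$ of Lemma~\ref{closure}.

We will use two standard criteria for a path to be quasigeodesic.

\begin{lem}\label{concatenation}
Let $x_0,\dots,x_r$ be points of a geodesic hyperbolic space. Suppose that they lie within distance $R$ of points $x_0',\dots,x_r'$ that appear in this order on a geodesic, with $d(x'_{i-1},x'_i)\geq\frac12$. Every concatenation of $K$-quasigeodesics from $x_{i-1}$ to $x_i$ is a $K'$-quasigeodesic, where $K'$ depends only on $K$, $R$ and the space.
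\end{lem}
\begin{proof}
By the Morse Lemma, the $i$-th path stays uniformly close to $[x'_{i-1},x'_i]$. Its length is at most a constant multiple of $d(x'_{i-1},x'_i)$. Summing over the paths traversed by a given subpath, with an additive error for the first and last, gives the required bound.
\end{proof}

\begin{lem}\label{powers}
Suppose that $G$ is torsion-free. Let $Y\subseteq G\setminus\{1\}$ and $B\subseteq G$ be finite, with a word fixed for each of their elements. There exist $k_0$ and $K$ such that
\[z_1^{k_1}b_1z_2^{k_2}b_2\cdots b_{r-1}z_r^{k_r}\]
is $K$-quasigeodesic whenever $z_i\in Y$, $b_i\in B$, $k_i\geq k_0$, and $z_i$ does not commute with $b_iz_{i+1}b_i^{-1}$ for any $i$.
\end{lem}
\begin{proof}
The axes of two non-commuting elements have no common endpoint. As $Y$ and $B$ are finite, the Gromov products at the junctions are bounded independently of the exponents. The local-to-global principle for quasigeodesics then applies; compare \cite{Olshanskii}.
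\end{proof}

The next result removes the difference between quasigeodesics and geodesics. Its proof is a variation on Cannon's cone type argument \cite{Cannon}.

\begin{prop}\label{geodesics}
Every morphic sequence is represented by an HD0L sequence of geodesic words.
\end{prop}
\begin{proof}
Consider a $K$-quasigeodesic word $s_1\cdots s_m$, with prefixes $x_0,\dots,x_m$. There are vertices $1=y_0,y_1,\dots,y_m=x_m$, in this order on a geodesic, with $d(x_i,y_i)\leq R$ for a constant $R=R(K)$. Let $B\subseteq G$ be the ball of radius $R$. Define functions $D_i$ on $B$ by $D_0(1)=0$, by $D_0(h)=\infty$ for $h\neq1$, and by
\[D_i(h):=\min_{h'\in B}\big(D_{i-1}(h')+d(h',s_ih)\big).\]
Thus $D_i(h)$ is the least length of a broken geodesic from $1$ to $x_ih$ with $j$-th corner in $x_jB$. The points $y_i$ show that $D_m(1)=|x_m|$.

For $i\geq1$ the function $D_i$ is $1$-Lipschitz, so $\overline D_i:=D_i-D_i(1)$ ranges over a finite set. It is determined by $\overline D_{i-1}$ and $s_i$. Hence a transducer can replace each letter $s_i$ with the pair $(\overline D_{i-1},s_i)$.

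A second transducer reads the result from right to left, starting in the state $h_m:=1$. In the state $h_i$, it uses a fixed rule to pick an element $h_{i-1}$ realising the minimum that defines $D_i(h_i)$. It then writes a geodesic word for $h_{i-1}^{-1}s_ih_i$. We have $h_0=1$, so these words concatenate to a representative of $x_m$ of length $D_m(1)$. Lemma~\ref{closure} concludes the proof.
\end{proof}

\subsection{Mapping tori.}

A \emph{mapping torus} of $G$ is a group $E$ with a surjection $E\to\Z$ whose kernel is $G$. A \emph{lift} is an element of $E$ that maps to $1\in\Z$. The \emph{palangre} of two lifts $\alpha,\beta$ is the sequence $(\alpha^n\beta^{-n})_{n\geq0}$ in $G$. If $\psi\in\Aut(G)$ is conjugation by $\alpha$ and $c:=\alpha\beta^{-1}$, the palangre is determined by
\begin{equation}\label{recursion}
w_0=1,\qquad w_{n+1}=\psi(w_n)\,c.
\end{equation}

The preimage $E_q$ of $q\Z$ is again a mapping torus, and $\alpha^q,\beta^q$ are lifts in it.

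\begin{lem}\label{passing to powers}
If the palangre of $\alpha^q,\beta^q$ is morphic, so is that of $\alpha,\beta$.
\end{lem}
\begin{proof}
We have $w_{qn+j}=\psi^j(w_{qn})\,w_j$, so each sequence $(w_{qn+j})_n$ is morphic.
\end{proof}

If $G$ is infinite cyclic, \eqref{recursion} shows that $w_n$ either equals $c^n$ or has period two. In both cases it is morphic.

We say that $E$ is \emph{polynomial} if, for every $g\in G$, the stable length of $\alpha^ng\alpha^{-n}$ is bounded by a polynomial in $n$. This does not depend on the lift $\alpha$. It passes to $E_q$ and to mapping tori of quasiconvex subgroups that are generated by the subgroup and a lift normalising it.

\section{Polynomially growing automorphisms.}\label{polynomial}

Throughout this section, $G$ is a torsion-free hyperbolic group and $E$ is a polynomial mapping torus of $G$. Our goal is the following special case of Theorem~E.

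\begin{thm}\label{polynomial case}
The palangre of any two lifts in $E$ is morphic.
\end{thm}

We begin by constructing an action of some $E_q$ on a tree. There are two constructions, according to the number of ends of $G$. By the \emph{rank} of a group, we mean the least size of a generating set.

\begin{lem}\label{free splitting}
Suppose that $G$ is a nontrivial free product. Some $E_q$ acts without inversions on a tree $T$ so that:
\begin{enumerate}
\item $G$ acts cocompactly, with trivial edge stabilisers;
\item vertex stabilisers in $G$ are free factors of smaller rank;
\item every edge is fixed by exactly one lift of $E_q$.
\end{enumerate}
\end{lem}
\begin{proof}
The outer automorphism defining $E$ preserves the conjugacy classes of the one-ended factors in the Grushko decomposition. It is therefore represented by a relative train track map on a minimal $G$-tree with trivial edge stabilisers \cite{CT,Lyman}. The top stratum is not a zero stratum, by minimality. It is not exponentially growing, since it would then yield an exponentially growing conjugacy class. Hence its transition matrix is a permutation matrix.

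Collapse all lower strata to obtain a tree $T$. The induced self-map of $T$ takes edges to edges. It permutes the $G$-orbits of edges, and these orbits are free, so it is bijective on edges. Thus it is an automorphism of $T$, and the action of $G$ extends to $E$. Vertex stabilisers are proper free factors, so they have smaller rank by Grushko's Theorem. Finally, choose $q$ so that $E_q$ acts trivially on $T/G$.
\end{proof}

\begin{lem}\label{chains}
Suppose that $G$ is one-ended. In some $E_q$ there is a lift that is joined to each of its $G$-conjugates by a finite chain of lifts, each commuting with the next.
\end{lem}
\begin{proof}
Consider the canonical cyclic JSJ splitting of $G$. A power of the outer automorphism defining $E$ preserves each vertex group up to conjugacy. It induces inner automorphisms of the rigid and cyclic vertex groups, and mapping classes of the surface vertex groups \cite{Sela,Bowditch,Levitt05}. Refine the splitting along the reducing curves of these mapping classes \cite{Thurston}. There are no pseudo-Anosov pieces, because vertex groups are quasiconvex and $E$ is polynomial.

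We obtain a $G$-tree, possibly a point, with infinite cyclic edge stabilisers. For a suitable $q$, each of its vertex stabilisers is centralised by a lift of $E_q$.

Two lifts that centralise a common nontrivial element of $G$ commute. Indeed, both centralise the maximal cyclic subgroup containing that element, and their quotient lies in this subgroup. Thus, if $\gamma$ centralises the stabiliser of a vertex $v$, a path from $v$ to $gv$ provides a chain from $\gamma$ to $g\gamma g^{-1}$.
\end{proof}

In the situation of Lemma~\ref{chains}, replace $E$ with $E_q$. Let $\mc L$ be the set of lifts that can be joined by such a chain to the lift given by the lemma. It is invariant under conjugation by $E$.

A \emph{line} is a set $Z\delta$, where $\delta\in\mc L$ and $Z\leq G$ is a maximal cyclic subgroup centralised by $\delta$. Lines consist of pairwise commuting elements of $\mc L$, and any two distinct commuting elements of $\mc L$ lie on exactly one line. Let $T$ be the bipartite incidence graph of $\mc L$ and the set of lines. It is connected and $E$ acts on it by conjugation.

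Suppose that a path without backtracking in $T$ visits the lifts $\delta_0,\dots,\delta_r$, and set $z_i:=\delta_{i-1}\delta_i^{-1}$. Each $z_i$ is nontrivial. The elements $z_i$ and $z_{i+1}$ lie in distinct maximal cyclic subgroups, so they do not commute. Moreover
\begin{equation}\label{twists}
\delta_{i-1}^k\delta_i^{-k}=z_i^k\qquad\text{for all }k\geq0.
\end{equation}

\begin{lem}\label{tree of lifts}
The graph $T$ is a tree. No nontrivial element of $G$ fixes a ray pointwise, and every lift outside $\mc L$ acts hyperbolically.
\end{lem}
\begin{proof}
In the notation above, $\delta_0^k\delta_r^{-k}=z_1^k\cdots z_r^k$. For $r\geq1$ and large $k$, this is nontrivial by Lemma~\ref{powers}. Hence $\delta_0\neq\delta_r$ and $T$ has no cycles. An element of $G$ fixing $\delta_0,\delta_1,\delta_2$ commutes with $z_1$ and $z_2$, so it is trivial.

A lift that fixes $\delta\in\mc L$ commutes with $\delta$, so it lies in $\mc L$. If a lift $\alpha$ fixes a line $Z\delta$, then $\alpha\delta^{-1}\in G$ normalises $Z$. Hence $\alpha\delta^{-1}\in Z$, and again $\alpha\in\mc L$.
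\end{proof}

\begin{proof}[Proof of Theorem~\ref{polynomial case}]
We argue by induction on the rank of $G$. Cyclic groups have already been dealt with. By Lemma~\ref{passing to powers}, we can assume that $E$ acts on the tree $T$ of Lemma~\ref{free splitting} or on that of Lemma~\ref{tree of lifts}. We refer to these as the \emph{free} and the \emph{one-ended} case.

By a \emph{site} we mean an edge of $T$ in the free case, and a vertex in $\mc L$ in the one-ended case. Each site $s$ determines a lift $\delta_s$ that fixes it, and $\delta_{xs}=x\delta_sx^{-1}$ for all $x\in E$. If $s,s'$ are consecutive sites on a geodesic, the palangre of $\delta_s,\delta_{s'}$ is morphic. This follows from \eqref{twists} in the one-ended case. In the free case, it follows from the inductive hypothesis, since both lifts fix the common vertex of $s$ and $s'$.

Now let $\alpha,\beta$ be arbitrary lifts. We first dispose of two degenerate situations. In the free case, if $\alpha$ and $\beta$ fix a common vertex, we conclude by induction. In either case, suppose that they are hyperbolic with the same repelling end. The stabiliser of this end in $G$ is cyclic, as no nontrivial element fixes a ray. It is normalised by $\alpha$ and contains $\alpha\beta^{-1}$, so the palangre is one in a cyclic subgroup and is morphic.

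Otherwise, associate with $\alpha$ its repelling end if it is hyperbolic. If it is elliptic, associate with it a fixed vertex, which in the one-ended case we take to be $\alpha$ itself. Do the same for $\beta$, and let $I\subseteq T$ be the geodesic from the first point to the second.

If $\alpha$ is elliptic, let $s$ be the first site of $I$. If it is hyperbolic, let $s$ be a site far enough back that the part of $I$ preceding $s$ lies in the axis of $\alpha$. Choose a site $s'$ for $\beta$ at the other end of $I$ in the same way, so that $s'$ does not precede $s$. We have
\begin{equation}\label{three factors}
\alpha^n\beta^{-n}=(\alpha^n\delta_s^{-n})\cdot(\delta_s^n\delta_{s'}^{-n})\cdot(\beta^n\delta_{s'}^{-n})^{-1}.
\end{equation}

The middle factor is the product of the palangres of consecutive sites between $s$ and $s'$. If $\alpha$ is elliptic, the first factor is trivial in the one-ended case, and it is a palangre in a vertex group in the free case.

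Suppose that $\alpha$ is hyperbolic. Let $\alpha^{-1}s=s_0,s_1,\dots,s_p=s$ be the consecutive sites on its axis. Write $\delta_j:=\delta_{s_j}$ and $b:=\delta_p^{-1}\alpha\in G$. Since $\delta_0=\alpha^{-1}\delta_p\alpha$, we have $b\,\delta_0^k\delta_p^{-k}=\delta_p^{k-1}\alpha\delta_p^{-k}$. It follows that
\begin{equation}\label{blocks}
\alpha^n\delta_s^{-n}=\prod_{k=1}^n b\,(\delta_0^k\delta_1^{-k})(\delta_1^k\delta_2^{-k})\cdots(\delta_{p-1}^k\delta_p^{-k}).
\end{equation}
The last factor of \eqref{three factors} is expanded in the same way.

Replace each of the finitely many morphic sequences in these expansions with an HD0L sequence of uniform quasigeodesics. In the one-ended case, use powers of a fixed word for each $z_i$. By Lemma~\ref{closure}, we obtain an HD0L sequence of words representing $\alpha^n\beta^{-n}$. It remains to show that these are uniform quasigeodesics.

\emph{The free case.} Let $X$ be the graph obtained from $T$ by equivariantly replacing each vertex with a Cayley graph of its stabiliser. The group $G$ acts geometrically on $X$, and the midpoints of the edges of $T$ separate $X$.

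The partial product of \eqref{blocks} that ends with the factor $\delta_{j-1}^k\delta_j^{-k}$ equals $\alpha^k\delta_j^{-k}$. It carries the edge $s_j$ to $\alpha^ks_j$. Likewise, the partial products ending in the middle factor of \eqref{three factors} carry the edges $e$ between $s$ and $s'$ to the edges $\alpha^ne$. The last factor is symmetric to the first. Thus the partial products carry edges from a fixed finite set to the successive edges of a subsegment of $\alpha^nI$. The midpoints of these edges appear in order on every geodesic of $X$ joining a point before the first to a point after the last. Lemma~\ref{concatenation} applies.

\emph{The one-ended case.} Our word is a product of powers as in Lemma~\ref{powers}. Two adjacent powers with no letter $b$ between them come from consecutive steps along $I$, so their bases do not commute.

The remaining junctions have the form $z_p^k\,b\,z_1^{k+1}$, or the analogous form for $\beta$. The element $\alpha z_1\alpha^{-1}$ is associated with the step that follows $s$ on the axis of $\alpha$. In particular, it commutes with $\delta_p$ and not with $z_p$. Hence $bz_1b^{-1}=\alpha z_1\alpha^{-1}$ does not commute with $z_p$. For $n\geq k_0$, exponents smaller than $k_0$ occur only in a prefix and a suffix of bounded length. Lemma~\ref{powers} applies to the rest of the word.
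\end{proof}

\section{Cutting a ladder.}\label{ladders}

In this section we remove the growth assumption from Theorem~\ref{polynomial case}.

\begin{thm}\label{torsion-free case}
In a torsion-free hyperbolic group $G$, every palangre is morphic.
\end{thm}

Fix a mapping torus $E$ and lifts $\alpha,\beta$. Let $\psi$, $c$ and $w_n$ be as in \eqref{recursion}. Choose a geodesic $\gamma_n$ from $1$ to $w_n$ in the Cayley graph, whose triangles we assume to be $\delta$-thin. The geodesics $\gamma_n$ form a ladder in the sense of Mitra \cite{Mitra}: the maps $\psi^{\pm1}$ take $\gamma_n$ uniformly close to $\gamma_{n\pm1}$. Note that $\gamma_0$ is a point.

\subsection{Flaring.}

We rely on the main result of \cite{DK}.

\begin{thm}[Dahmani--Krishna]\label{DK}
There is a finite, possibly empty, malnormal family $\mc P$ of nontrivial quasiconvex subgroups of $G$ whose conjugacy classes are permuted by $\psi$, and which has the following properties. The conjugacy classes of elements of these subgroups grow polynomially under $\psi$, and $E$ is hyperbolic relative to their mapping tori.
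\end{thm}

Let $\mc C$ be the set of left cosets of members of $\mc P$, and let $\rd$ be the metric of the coned-off Cayley graph. We call $\rd$ the \emph{relative distance}, and we identify each $C\in\mc C$ with its cone point when measuring it. Identifying cosets with their stabilisers, we get an action of $\psi$ on $\mc C$. The coset $\psi C$ is at bounded Hausdorff distance from the set $\psi(C)$.

By the converse to the combination theorem of Mj and Reeves \cite[Section~4]{MR}, relative hyperbolicity of $E$ implies that hallways flare and that cone-bounded hallways strictly flare. Explicitly, there are $m\geq1$, $\mu>1$ and $M_0$ such that
\[\mu\cdot\rd(x,y)\leq\max\big\{\rd(\psi^mx,\psi^my),\ \rd(\psi^{-m}x,\psi^{-m}y)\big\}\]
whenever $\rd(x,y)\geq M_0$, and also whenever $x,y$ are distinct cone points. A pair that is expanded in one direction by this inequality continues to be expanded in that direction. Thus, using Lemma~\ref{passing to powers} to replace $\alpha,\beta$ with powers, we can assume the following.
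\begin{itemize}
\item[(F1)] If $x,y\in G$ and $\rd(x,y)\geq M_0$, then $\psi$ or $\psi^{-1}$ multiplies $\rd(x,y)$ by at least $10$.
\item[(F2)] For every $L$ there is $j$ such that no distinct $C,C'\in\mc C$ satisfy $\rd(\psi^iC,\psi^iC')\leq L$ for all $0\leq i\leq j$.
\end{itemize}

Choose nearest-point projections $\pi_C\colon G\to C$ equivariantly, and set $d_C(x,y):=d(\pi_Cx,\pi_Cy)$. There is a constant $\kappa$ for which the following standard facts hold; see for instance \cite{Sisto}.
\begin{itemize}
\item[(P1)] If $d_C(x,y)\geq\kappa$, every geodesic from $x$ to $y$ passes within $\kappa$ of $\pi_Cx$ and then within $\kappa$ of $\pi_Cy$.
\item[(P2)] If $x',y'$ lie within $R$ of $[x,y]$, then $d_C(x',y')$ exceeds $d_C(x,y)$ by at most a constant depending on $R$.
\item[(P3)] If $y\in[x,z]$, then $\rd(x,z)\geq\rd(x,y)+\rd(y,z)-\kappa$.
\item[(P4)] Upper bounds on $\rd(x,y)$ and on $\sup_Cd_C(x,y)$ give an upper bound on $d(x,y)$.
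\item[(P5)] The quantities $d_C(x,y)$ and $d_{\psi C}(\psi x,\psi y)$ agree up to uniform multiplicative and additive constants.
\end{itemize}

Fix $R\geq\kappa+4\delta$ such that $\psi$ takes the $2\delta$-neighbourhood of $\gamma_n$ into the $R$-neighbourhood of $\gamma_{n+1}$, for all $n$. Our first observation is that, along the ladder, (F1) always holds in the forward direction.

\begin{lem}\label{expansion}
There is an integer $M\geq100R$ with the following property. If $n\geq0$, the points $x,y\in G$ lie within $R$ of $\gamma_n$, and $\rd(x,y)\geq M$, then $\rd(\psi x,\psi y)\geq10\,\rd(x,y)$.
\end{lem}
\begin{proof}
Take $M\geq M_0$ large and suppose that $x,y$ is a counterexample with $n$ minimal. We have $n\geq1$, since $\gamma_0$ is a point. By (F1), we have $\rd(\psi^{-1}x,\psi^{-1}y)\geq10\,\rd(x,y)$.

Choose $x',y'\in\gamma_{n-1}$ at uniformly bounded distance from $\psi^{-1}x,\psi^{-1}y$. If $M$ is large enough, then $\rd(x',y')\geq9\,\rd(x,y)$ and $\rd(\psi x',\psi y')\leq2\,\rd(x,y)$. Hence $x',y'$ is a counterexample at time $n-1$, a contradiction.
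\end{proof}

We say that $C\in\mc C$ is \emph{$\Theta$-deep at time $n$} if $d_C(1,w_n)\geq\Theta$.

\begin{lem}\label{isolation}
For every $L$ there is $\Theta$ such that any two distinct cosets that are $\Theta$-deep at the same time $n\geq0$ have relative distance greater than $L$.
\end{lem}
\begin{proof}
We can assume that $L$ is large. Let $j$ be given by (F2), and suppose that $C\neq C'$ are $\Theta$-deep at time $n$ with $\rd(C,C')\leq L$. If $\Theta$ is large enough, (P5) shows that $\psi^{-i}C$ and $\psi^{-i}C'$ are $\kappa$-deep at time $n-i$ for all $0\leq i\leq j$. In particular $n>j$, as nothing is deep at time $0$.

By (P1), these cosets contain points within $R$ of $\gamma_{n-i}$. If their relative distance exceeded $L$ for some $i\geq1$, Lemma~\ref{expansion} would show that it exceeds $L$ for $i-1$ as well. Hence it is at most $L$ for all $0\leq i\leq j$, which contradicts (F2).
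\end{proof}

\subsection{Cuts.}

We now look for points that can follow the ladder forever using only a finite memory.

\begin{lem}\label{probes}
There is a constant $K$ with the following property. Let $u,v$ lie within $R$ of $\gamma_n$, with $\rd(u,v)\geq6M$. Every geodesic $[u,v]$ contains points $x,y$, both at distance at least $M$ from $u$ and $v$, such that
\[\rd(x,y)=M,\qquad d(x,y)\leq K,\qquad\rd(u,x)\leq6M.\]
\end{lem}
\begin{proof}
Choose successive vertices $u=z_0,z_1,\dots,z_4$ on $[u,v]$ with $\rd(z_{i-1},z_i)=M$. We show that one of the pairs $(z_1,z_2)$ and $(z_3,z_4)$ works.

Suppose that $d_C(z_1,z_2)$ and $d_{C'}(z_3,z_4)$ are both very large. By (P1), the cosets $C$ and $C'$ come within $\kappa$ of $[z_1,z_2]$ and $[z_3,z_4]$ respectively. By (P3), they are distinct and $\rd(C,C')\leq5M$. By (P2), both are very deep at time $n$. This contradicts Lemma~\ref{isolation}. Hence all projections of one of the two pairs are uniformly bounded, and we conclude by (P4).
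\end{proof}

A \emph{probe at time $n$} is a pair $(x,y)$ of points within $2\delta$ of $\gamma_n$ such that $\rd(x,y)=M$ and $d(x,y)\leq K$. Its \emph{position} is $x$ and its \emph{state} is $x^{-1}y$.

We will repeatedly use the following consequence of the thinness of quadrilaterals.
\begin{itemize}
\item[$(*)$] If $u,v$ lie within $R$ of $\gamma_n$, every point of $[u,v]$ at distance at least $M$ from $u$ and $v$ lies within $2\delta$ of $\gamma_n$.
\end{itemize}
Thus the pairs provided by Lemma~\ref{probes} are probes. More importantly, a translate of such a pair is a probe at time $n'$ as soon as the corresponding translates of $u,v$ lie within $R$ of $\gamma_{n'}$.

Let $(x,xh)$ be a probe at time $n$. By Lemmas~\ref{expansion} and~\ref{probes}, a geodesic from $\psi(x)$ to $\psi(xh)$ contains a probe at time $n+1$, far from its endpoints. Write this probe as $(\psi(x)e_h,\,\psi(x)e_hh^+)$. We make this choice of $e_h,h^+\in G$ once for each state $h$ that occurs. By $(*)$, the same formula then gives a probe at time $n+1$ for \emph{every} $n$ and every probe at time $n$ with state $h$. We call it the \emph{successor}.

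A \emph{cut at time $n$} is either a probe at time $n$ or one of the two endpoints of $\gamma_n$. We give the endpoints two special states, with $h^+=h$; we set $e_h=1$ for the left endpoint and $e_h=c$ for the right one. To summarise, there are finitely many states, and a cut with position $x$ and state $h$ has a successor with position $\psi(x)e_h$ and state $h^+$. We will often denote a cut by its position.

Fix an even integer $D$ that is large compared to all previous constants and to all $|e_h|$.

\begin{lem}\label{subdivision}
Let $u,v$ lie within $R$ of $\gamma_n$, with $\rd(u,v)>4D$. A geodesic $[u,v]$ contains probes, far from its endpoints as in $(*)$, whose positions divide it into arcs with endpoints at relative distance between $D$ and $4D$. For the last arc, this distance is at least $2D$.
\end{lem}
\begin{proof}
Take $z\in[u,v]$ with $\rd(u,z)=3D/2$ and apply Lemma~\ref{probes} to $[z,v]$. We obtain a probe whose position $x$ satisfies $D\leq\rd(u,x)\leq2D$. Thus $\rd(x,v)\geq2D$. If $\rd(x,v)>4D$, repeat with $x$ in place of $u$.
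\end{proof}

\subsection{Pieces.}

A \emph{configuration at time $n$} is a sequence of cuts $1=x_0,x_1,\dots,x_r=w_n$ at time $n$, beginning and ending with the two endpoints, such that:
\begin{itemize}
\item their nearest points on $\gamma_n$ appear in this order;
\item $\rd(x_{i-1},x_i)\leq9D$ for all $i$;
\item $\rd(x_{i-1},x_i)\geq D$ for all $i$, unless $r=1$.
\end{itemize}
A \emph{piece} is a pair $(x,y)$ of consecutive cuts. Its \emph{type} consists of the two states and the element $x^{-1}y$. At time $0$ there is a configuration with a single piece. We are going to define a rule that produces a configuration at time $n+1$ from one at time $n$.

Fix a large constant $\Theta$. We say that the piece $(x,y)$ is \emph{long} if $d_C(x,y)\geq\Theta$ for some $C\in\mc C$, and \emph{short} otherwise. By (P2) and (P5), we can choose $\Theta$ so that, for such a coset $C$:
\begin{itemize}
\item $C$ and $\psi C$ are deep enough, at times $n$ and $n+1$ respectively, for Lemma~\ref{isolation} to apply with $L=20D$;
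\item the successors $x',y'$ of $x,y$ satisfy $d_{\psi C}(x',y')\geq\kappa$.
\end{itemize}
In particular, the coset $C$ of a long piece is unique. The \emph{left type} of a long piece consists of the state of $x$ and the coset $x^{-1}C$. Its \emph{right type} consists of the state of $y$ and the coset $y^{-1}C$.

\begin{lem}\label{finiteness}
There are only finitely many types of short pieces, and only finitely many left types and right types of long pieces.
\end{lem}
\begin{proof}
The first statement follows from (P4). For a long piece $(x,y)$ with coset $C$, the point $\pi_Cx$ lies within $\kappa$ of $[x,y]$. By (P3), this bounds $\rd(x,\pi_Cx)$. By (P2) and the uniqueness of $C$, it also bounds $d_{C'}(x,\pi_Cx)$ for every $C'\neq C$, while $d_C(x,\pi_Cx)=0$. Hence (P4) bounds $d(x,C)$. The same holds for $y$.
\end{proof}

We now describe the rule. First replace every cut with its successor. By Lemma~\ref{expansion}, consecutive cuts at relative distance at least $D$ have successors at relative distance at least $D$. The order is preserved, because $\psi$ is a quasi-isometry and $D$ is large. Then, for each piece $(x,y)$ with successors $x',y'$, insert new cuts between $x'$ and $y'$ as follows.

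\emph{Short pieces.} If $\rd(x',y')>4D$, insert probes along a geodesic $[x',y']$ as in Lemma~\ref{subdivision}. We make this choice once for each type and transport it by left translations. By $(*)$, the inserted pairs are probes for every occurrence of the type.

\emph{Long pieces.} Let $C$ be the coset of the piece, and set $u:=\pi_{\psi C}(x')$ and $v:=\pi_{\psi C}(y')$. By (P1), the points $u,v$ lie within $R$ of $\gamma_{n+1}$, and $x',u,v,y'$ appear along it in this order up to a bounded error. If $\rd(x',u)>4D$, insert probes along $[x',u]$ as in Lemma~\ref{subdivision}. We make this choice once for each \emph{left} type; this is legitimate by $(*)$, as the left type determines $x'^{-1}u$. Similarly, if $\rd(y',v)>4D$, insert probes along $[y',v]$ in a way that depends only on the right type. The points $u$ and $v$ do not become cuts.

The new pieces between $x'$ and $y'$ are the \emph{children} of $(x,y)$. If $(x,y)$ is long, one child spans the gap between $u$ and $v$. We call it the \emph{middle child}, and we call the others \emph{left} and \emph{right children}. The endpoints of the middle child are at relative distance at most $8D+1$. If any probe was inserted, they are at relative distance at least $D$, by (P3) and the last sentence of Lemma~\ref{subdivision}. Thus we have obtained a configuration at time $n+1$.

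The type of a piece determines the types of its children. For a long piece, the left type alone determines the types of the left children, and similarly on the right. If the middle child is long, its coset is $\psi C$ by Lemma~\ref{isolation}. In that case, its left and right types are determined by the left and right types of its parent, respectively.

Given a long piece $p$, set $p_0:=p$ and let $p_{k+1}$ be the middle child of $p_k$, for as long as $p_k$ is long. We say that $p$ is \emph{persistent} if this never terminates.

\begin{lem}\label{persistent}
Let $p$ be persistent and write $p_k=(x_k,y_k)$. The sequence $x_k^{-1}y_k$ is morphic.
\end{lem}
\begin{proof}
By Lemma~\ref{finiteness}, the left and right types of $p_k$ are eventually periodic, say with common period $q$. We have $x_{k+1}=\psi(x_k)f_k$, where $f_k$ depends only on the left type of $p_k$, and similarly for $y_k$.

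Fix $k$ in the periodic range and set $h_j:=x_{k+qj}^{-1}y_{k+qj}$. It suffices to show that $(h_j)_j$ is morphic. There are $e,e'\in G$, independent of $j$, such that
\[x_{k+q(j+1)}=\psi^q(x_{k+qj})\,e,\qquad y_{k+q(j+1)}=\psi^q(y_{k+qj})\,e'.\]
Set $\alpha':=e^{-1}\alpha^q$ and $\beta':=h_0e'^{-1}\alpha^qh_0^{-1}$. These are lifts in $E_q$, and
\[h_j=\alpha'^{\,j}\beta'^{\,-j}h_0.\]

Let $C$ be the coset of $p_k$ and let $Q\leq G$ be the stabiliser of $x_k^{-1}C$. The piece $p_{k+q}$ has coset $\psi^qC$ and the same left type as $p_k$. This says that $\alpha'$ normalises $Q$. In the same way, $e'^{-1}\alpha^q$ normalises the stabiliser $h_0^{-1}Qh_0$ of $y_k^{-1}C$, so $\beta'$ normalises $Q$. By malnormality, $\alpha'\beta'^{-1}\in Q$.

Thus $\alpha',\beta'$ are lifts in a mapping torus of $Q$, which is polynomial by Theorem~\ref{DK}. Their palangre is morphic in $Q$ by Theorem~\ref{polynomial case}. It is morphic in $G$ because $Q$ is quasiconvex.
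\end{proof}

\begin{proof}[Proof of Theorem~\ref{torsion-free case}]
Apply the rule repeatedly, starting from the configuration at time $0$. Consider the types of all short pieces, of their children, and of the left and right children of long pieces. By Lemma~\ref{finiteness}, there are finitely many. For each such type $p$ that is long and not persistent, add the finitely many types $p_1,p_2,\dots$ We obtain a finite set $\mc A$ of types. It contains the children of each of its non-persistent members.

For $p\in\mc A$, we define a word $W_p(n)$ that spells out the $n$-th generation of descendants of $p$. If $p$ is not persistent, let $W_p(0)$ be a geodesic word for the element $x^{-1}y$ in its type, and set
\[W_p(n+1):=W_{p^1}(n)\cdots W_{p^r}(n),\]
where $p^1,\dots,p^r$ are the children of $p$.

If $p$ is persistent, let $V_p(n)$ be an HD0L sequence of uniform quasigeodesics provided by Lemma~\ref{persistent}. If $a$ and $b$ are the left and right types of $p$, set
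\[W_p(n):=L_a(n)\,V_p(n)\,R_b(n).\]
Here $L_a$ is defined for all left types $a$ of persistent pieces. The word $L_a(0)$ is empty and
\[L_a(n+1):=W_{p^1}(n)\cdots W_{p^r}(n)\,L_{a^+}(n),\]
where $p^1,\dots,p^r\in\mc A$ are the left children determined by $a$, and $a^+$ is the left type of the middle child. The words $R_b(n)$ are defined symmetrically.

These finitely many sequences form a system, together with systems containing the $V_p$. In particular, if $p$ is the piece at time $0$, then $W_p(n)$ is HD0L. By construction, $W_p(n)$ is a concatenation of uniform quasigeodesics joining the consecutive cuts of the configuration at time $n$. It represents $w_n$, and it is a uniform quasigeodesic by Lemma~\ref{concatenation}.
\end{proof}

\begin{proof}[Proof of Theorem~E]
Let $G_0\leq G$ be a torsion-free characteristic subgroup of finite index. The map $w\mapsto\psi(w)c$ of \eqref{recursion} induces a permutation of $G/G_0$, so $\alpha^q\beta^{-q}\in G_0$ for some $q\geq1$. Hence $\alpha^q,\beta^q$ are lifts in a mapping torus of $G_0$. We conclude by Theorem~\ref{torsion-free case} and Lemma~\ref{passing to powers}.
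\end{proof}

\section{Lengths of iterates.}\label{lengths}

Let $G$ be a virtually torsion-free hyperbolic group, with $S$, $\varphi$ and $g$ as in the introduction.

\begin{proof}[Proof of Theorem~B]
In $G\rtimes_\varphi\langle t\rangle$, we have $\varphi^n(g)=t^n(gtg^{-1})^{-n}\cdot g$. This sequence is morphic by Theorem~E, and Proposition~\ref{geodesics} applies.
\end{proof}

To deal with stable lengths, we use a uniform version of the argument by which Gromov and Delzant showed that they are rational numbers \cite{Gromov,Delzant}.

\begin{lem}\label{stable}
There is $m\geq1$ such that $m\,\ell_S(h)=|h^{2m}|-|h^m|$ for all $h\in G$.
\end{lem}
\begin{proof}
We will take $m$ divisible by the orders of all torsion elements, so assume that $h$ has infinite order. Stable lengths of such elements are bounded away from zero. Replacing $h$ with a fixed power, we can thus assume that $\ell_S(h)$ is large.

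Let $x$ be a point nearest to $1$ on a uniform quasi-axis of $h$. There is a ball $B$ about $x$, of radius independent of $h$, such that for $j\geq1$ every geodesic from $1$ to $h^j$ meets $B,hB,\dots,h^jB$ in this order. Define functions on $B$ by
\[F_0(b):=|b|,\qquad F_i(b):=\min_{b'\in B}\big(F_{i-1}(b')+d(b',hb)\big).\]
Then $|h^j|=\min_{b\in B}(F_j(b)+|b|)$.

The $F_i$ are $1$-Lipschitz and integer-valued. Up to additive constants, they range over a set of size at most some $N$ independent of $h$. Moreover, $F_{i-1}$ determines $F_i$, compatibly with adding constants. Setting $p:=N!$, it follows that $|h^{j+p}|-|h^j|$ does not depend on $j\geq N$. Its value must be $p\,\ell_S(h)$. Any positive multiple of $p$ has the same property.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $A,a,\sigma,\tau$ be given by Theorem~B. Let $\mathsf M$ be the incidence matrix of $\sigma$, and let $\mathsf v$ be the vector recording the lengths of the words $\tau(b)$, $b\in A$. Then
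\begin{equation}\label{matrix}
|\varphi^n(g)|_S=\mathsf v^{\top}\mathsf M^n\mathsf e_a,
\end{equation}
where $\mathsf e_a$ is the basis vector of $a$. Thus the first series equals $\mathsf v^{\top}(1-z\mathsf M)^{-1}\mathsf e_a$, which is rational. By Lemma~\ref{stable}, the second series is a linear combination of the first series for the elements $g^{2m}$ and $g^m$.
\end{proof}

\begin{proof}[Proof of Corollary~C]
The matrix and vectors in \eqref{matrix} have non-negative integer entries. By Perron--Frobenius theory \cite[Chapter~8]{BR}, there is $q$ such that, on each residue class modulo $q$, the sequence \eqref{matrix} is either eventually zero or asymptotic to some $c\,n^d\lambda^n$, with $c>0$ and $\lambda\geq1$ algebraic. The first option is excluded because $g\neq1$. Since $\varphi$ is bi-Lipschitz, $d$ and $\lambda$ do not depend on the residue class.
\end{proof}

\begin{proof}[Proof of Corollary~D]
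Every geodesic word representing an element of $H$ traces a loop in a fixed finite ball of the Schreier graph of $H\backslash G$. Adding a fail state to this ball, we obtain a finite automaton that accepts a geodesic word exactly when it represents an element of $H$. By Theorem~B and part~$(4)$ of Lemma~\ref{closure}, the condition $\varphi^n(g)\in H$ is eventually periodic in $n$.
\end{proof}

\end{document}
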